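\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\Sha}{\mathrm{I\!I\!I}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kb}{\overline k}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\chap}[1]{\par\vskip0.4in\noindent{\large\bf #1}\par\nobreak}
\newcommand{\sect}[1]{\par\vskip0.25in\noindent{\bf #1}\par\nobreak\medskip}
\newcommand{\para}[1]{\par\medskip\noindent(#1)\ }
\newcommand{\stm}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\medskip\noindent{\it Proof.}\ }
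\newcommand{\eop}{\hfill$\square$\par}

\begin{document}

\begin{center}
{\large\bf Finiteness of Tate-Shafarevich groups in rank one\\
for a class of Jacobians over global function fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}
\medskip

Let $q$ be odd and let $A/\mathbb F_q(t)$ be the Jacobian of the curve $y^2=g(t)f(x)(x-t)$, where $f,g$ are coprime squarefree polynomials, not both of even degree. These abelian varieties occur in every dimension and have endomorphism ring $\mathbb Z$, so beyond dimension one they have no Drinfeld-Heegner points. We prove that if the analytic rank or the Selmer corank of $A$ is at most one, then its Tate-Shafarevich group is finite and the Birch and Swinnerton-Dyer conjecture holds. The rational points come from a construction of Kuga-Satake type for surfaces of arbitrary geometric genus, in which a Clifford algebra acts by correspondences on a variety of matrix factorizations.

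\bigskip
\centerline{{\bf Mathematics Subject Classification:} 11G10, 11G40, 14C25, 14D24, 14G10}
\centerline{{\bf Keywords:} Jacobians, Tate-Shafarevich groups, function fields, Clifford algebras}

\bigskip
\centerline{\bf Table of Contents}
\medskip

\noindent Chapter 1. Preliminaries

\noindent Chapter 2. Clifford algebras and algebraic cycles

\noindent Chapter 3. Parabolic bundles and matrix factorizations

\noindent Chapter 4. The spin module

\noindent Chapter 5. Proofs of the main theorems

\chap{Chapter 1. Preliminaries}

\sect{1.1. Introduction}

Let $A$ be an abelian variety over a global field $F$ of characteristic $p>0$. The rank of $A(F)$ is at most the order of $L(A/F,s)$ at $s=1$. Equality holds exactly when the Tate-Shafarevich group $\Sha(A/F)$ is finite, and the whole Birch and Swinnerton-Dyer conjecture then follows ([19], [11]). To prove finiteness of $\Sha(A/F)$ is therefore to construct rational points.

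For elliptic curves there are the Drinfeld-Heegner points. Brown proved, for a class of curves on which such a point has infinite order, that $\Sha$ is finite [1], and he determined the structure of its $l$-primary part for a set of primes $l$ of positive density [2]. Formulas of Gross-Zagier type show that analytic rank one suffices for finiteness (see Ulmer [20], Yun and Zhang [22], and Qiu [18] for the general case). These points lie on quotients of Jacobians of modular curves, so the method is confined to abelian varieties of $\mathrm{GL}_2$-type. The other known cases of positive rank come from special surfaces satisfying the Tate conjecture, such as K3 surfaces and surfaces dominated by products of curves.

In this paper we prove the rank one theorem for a class of abelian varieties of arbitrary dimension with full symplectic monodromy.

\stm{1.1.1. Theorem.} {\sl Let $k$ be a finite field of odd characteristic $p$ and put $F=k(t)$. Let $f,g$ be coprime squarefree polynomials over $k$, not both of even degree, with $\deg f\ge2$. Let $A/F$ be the Jacobian of the curve
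$$y^2=g(t)f(x)(x-t),$$
and let $l\ne p$ be a prime number.

\noindent{\rm(i)} The corank of $\Sha(A/F)_{l^\infty}$ is not equal to $1$.

\noindent{\rm(ii)} Suppose that one of the following holds:

{\rm(a)} $\mathrm{ord}_{s=1}L(A/F,s)\le1$;

{\rm(b)} the Selmer group $\mathrm{Sel}_{l^\infty}(A/F)$ has corank at most $1$;

{\rm(c)} $\mathrm{rank}\,A(F)\ge\mathrm{ord}_{s=1}L(A/F,s)-1$.

\noindent Then $\Sha(A/F)$ is finite, $\mathrm{rank}\,A(F)=\mathrm{ord}_{s=1}L(A/F,s)$, and the Birch and Swinnerton-Dyer formula for the leading coefficient holds.}

\medskip
These $A$ are quadratic twists of the Jacobians studied by Katz and Sarnak [12, Chapter 10]. They have dimension $\lfloor\frac12\deg f\rfloor$ and geometric endomorphism ring $\mathbb Z$. If $f,g$ have odd degrees $m,n\ge5$, the associated surface is of general type and has geometric genus $(m-1)(n-1)/4$. We know of no earlier theorem of Gross-Zagier-Kolyvagin type for such a family. Combined with a theorem of Ellenberg and Landesman [6], it gives the Birch and Swinnerton-Dyer conjecture for almost all of these twists over large constant fields, half of them having rank one (Corollary 5.4.1).

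The method is as follows. Let $S$ be the surface and let $\varphi$ be the Frobenius on $H=H^2(S)(1)$. The isometry $-\varphi$ lifts to the Clifford algebra of $H$, which as a vector space is $\bigwedge H$. We prove that this lift is given by algebraic cycles on the powers of $S$ (Theorem 4.1.3). Its component of lowest degree spans the determinant of the space of Tate classes, and this takes the place of the Heegner point.

To obtain the cycles, we treat two twists $g_1,g_2$ together. We make their even Clifford algebra act by Hecke correspondences on the cohomology of a variety of polynomial matrices $M$ with $M^2=g_1g_2$ (Chapter 4). This variety is described by the fixed points of the involution $M\mapsto g_1g_2M^{-1}$. The Lefschetz formula then shows that its Euler characteristic is, up to sign, the dimension of a half-spin representation (Chapter 3). Traces of Frobenius give the lift for the sum of the two twists. Finally we separate the twists by a descent on degrees which uses the symmetry between $f$ and $g$ (Chapter 5).

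Several ideas come from earlier work. Yun and Zhang [22] proposed to span the determinant of the Selmer group by a cycle on a power of the surface; see also Logan and Weinstein [15]. The action of a Clifford algebra on geometric periods, and the use of its Frobenius traces as a Kolyvagin system, are due to Liu and Wang [14]; we prove directly the ramified case that we need. Our period is a geometric form of the twisted linear period of Guo and Jacquet [8]. Our Hecke eigensheaf is obtained by the rigidity method of Heinloth, Ng\^o and Yun [10]. Patrikis [17] used rigid local systems to construct motivic lifts of Kuga-Satake type.

We do not treat general abelian varieties, characteristic $2$, or twists in which $g$ and $f$ have a common root. In analytic rank at least two we obtain only what is stated in Theorem 1.1.1.

\sect{1.2. Notation}

Let

\medskip
$k$ be a finite field of odd characteristic $p$, with algebraic closure $\kb$;

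$l\neq p$ be a prime number and $\Lambda=\overline{\mathbb Q}_l$;

$H^*(Z)$, $H^*_c(Z)$ be the cohomology of $Z_{\kb}$ with coefficients in $\Lambda$;

$\varphi$ be the arithmetic Frobenius acting on these spaces;

$\str$ be the alternating sum of traces on a graded space;

$\eu(Z)$ be the Euler characteristic of $H_c^*(Z)$;

$\chi(u)$, for a unit $u$ on $Z$, be the rank one sheaf attached to the double cover $\sqrt u$.

\medskip
Tate twists are omitted in geometric arguments. For sheaves on stacks we use the six operations of [13]. By \emph{integration} along a smooth representable morphism we mean the trace map on cohomology with compact supports.

\para{1.2.1} If $\iota$ is an involution of a quasi-projective variety $Z$, then $\str(\iota\,|\,H^*_c(Z))=\eu(Z^\iota)$, because $p\ne2$ [5, Theorem 3.2]. Hence an \'etale double cover of $Z$ has Euler characteristic $2\eu(Z)$, and the rank one sheaf attached to it has Euler characteristic $\eu(Z)$.

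\sect{1.3. The surfaces $S(f,g)$}

\para{1.3.1} Let $S=S(f,g)$ be a smooth projective model over $k$ of $y^2=g(t)f(x)(x-t)$, fibred over the $t$-line, on which $y\mapsto-y$ acts. Put $H(S)=H^2(S)(1)$. The quotient of $S$ by the involution is rational, so the invariant part of $H(S)$ is spanned by divisor classes.

The fibration has the section $x=t$, $y=0$. Hence $\mathrm{Br}(S)\cong\Sha(A/F)$ [7, \S4], and the Kummer sequence gives
$$\mathrm{corank}\,\Sha(A/F)_{l^\infty}=\dim H(S)^{\varphi}-\mathrm{rank}\,\mathrm{NS}(S).\leqno(1.3.2)$$
We also use the following results of [19] and [11]. One has
$$\mathrm{rank}\,A(F)+\mathrm{corank}\,\Sha(A/F)_{l^\infty}=\mathrm{corank}\,\mathrm{Sel}_{l^\infty}(A/F)\le\mathrm{ord}_{s=1}L(A/F,s).\leqno(1.3.3)$$
If $\Sha(A/F)_{l^\infty}$ is finite for one prime $l$, then $\Sha(A/F)$ is finite and the full Birch and Swinnerton-Dyer conjecture holds for $A/F$.

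\para{1.3.4} Call $(f,g)$ an \emph{odd pair} if $f,g$ are coprime, squarefree and both of odd degree. Suppose this is so, with $\deg f\geq3$, and write
$$\deg f=m=N+1,\qquad N=2a,\qquad U=\mathbb A^1\setminus\{f=0\}.$$
Let $V$ be the local system of rank $N$ on $U$ given by the first cohomology of the curves $y^2=f(x)(x-t)$, and let $\omega$ be its symplectic form. It is tame. Its local monodromy is a transvection at each root of $f$ and is $-1$ at infinity. Its geometric monodromy is Zariski dense in $\mathrm{Sp}_N$, and is irreducible modulo every odd $l$. [See [12, Theorem 10.1.16] and [9]. There one root of $f$ is at infinity; moving it changes $V$ by a quadratic twist.]

\para{1.3.5} Let $X$ be a dense open subset of $U\setminus\{g=0\}$, let $\cC\to X$ be the smooth proper family $y^2=g(t)f(x)(x-t)$, and put $\cL=V\otimes\chi(g)$. The anti-invariant part of $H^2_c(\cC)$ is $H^1_c(X,\cL)$, and it carries the symmetric cup product pairing $\langle\ ,\ \rangle$. Let $H(f,g)$ be the part of $H^1_c(X,\cL)(1)$ of weight zero. It maps isomorphically to $H^1(\PP^1,j_*\cL)(1)$, where $j:X\to\PP^1$, so it is non-degenerate. As $\cL$ is tame and unramified at infinity,
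$$\dim H(f,g)=-2N+m+N\deg g=N(\deg g-1)+1.\leqno(1.3.6)$$
Take $S$ to contain $\cC$. The image of $H^2_c(\cC)$ in $H^2(S)$ is the orthogonal complement of the boundary curves. Hence $H(f,g)$ embeds isometrically in $H(S)$, and its orthogonal complement is spanned by divisor classes.

\chap{Chapter 2. Clifford algebras and algebraic cycles}

\sect{2.1. Algebraic tensors}

\para{2.1.1} Let $S/k$ be a smooth projective surface, possibly disconnected. A subspace $H\subseteq H(S)$ is \emph{admissible} if it is non-degenerate and $\varphi$-stable and $H^\perp$ is spanned by divisor classes over $\kb$. An element of $H^{\otimes n}$ is \emph{algebraic} if it lies in the $\Lambda$-span of the classes of cycles on $S^n_{\kb}$.

The K\"unneth projector onto $H^2(S)$ is algebraic, and hence so is the projector onto $H$. Therefore the tensor in $H\otimes H$ dual to the form is algebraic, and so is $\varphi\in\mathrm{End}(H)=H\otimes H$. Algebraic tensors are stable under tensor products, permutations and contractions.

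\para{2.1.2} Let $C(H)$ be the Clifford algebra, with $v^2=\langle v,v\rangle$, and let $C^+(H)$ be its even part. We identify $C(H)$ with $\bigwedge H\subset\bigoplus_nH^{\otimes n}$. For $c$ of parity $|c|$ and $v\in H$ we then have
$$vc=v\wedge c+i_vc,\qquad(-1)^{|c|}cv=v\wedge c-i_vc,\leqno(2.1.3)$$
where $i_v$ is contraction. Products of algebraic elements of $C(H)$ are algebraic.

For $u\in O(H)$, write $u$ as the product of the reflections in unit vectors $v_1,\dots,v_n$, and put $c(u)=v_1\cdots v_n$. This lift to the Pin group is well defined up to sign, and
$$u(v)\,c(u)=(-1)^{|c(u)|}c(u)\,v\qquad\text{for }v\in H.\leqno(2.1.4)$$
Its inverse $v_n\cdots v_1$ differs from it only by a sign in each degree.

\sect{2.2. The property (P)}

\stm{2.2.1. Definition.} An admissible space $H$ has \emph{property} (P) if $c(\varphi)$ and $c(-\varphi)$ are both algebraic. The surface $S$ has property (P) if $H(S)$ does.

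\stm{2.2.2. Lemma.} {\sl {\rm(i)} If two of the admissible spaces $H_1$, $H_2$, $H_1\perp H_2$ have {\rm(P)}, then so does the third.

\noindent{\rm(ii)} An admissible $H\subseteq H(S)$ has {\rm(P)} if and only if $S$ does. Property {\rm(P)} is a birational invariant of $S$, and it holds for rational surfaces.

\noindent{\rm(iii)} If $c(\varphi^j)$ and $c(-\varphi^j)$ are algebraic for some odd $j>0$, then $H$ has {\rm(P)}. In particular {\rm(P)} descends from extensions of $k$ of odd degree.

\noindent{\rm(iv)} Property {\rm(P)} for $S(f,g)$ is unchanged if $f$ or $g$ is multiplied by a constant, or if $f$ and $g$ are exchanged.}

\pf For any orthogonal decomposition, $c(u_1\oplus u_2)=\pm c(u_1)c(u_2)$. The inverse of an algebraic lift is algebraic, and (i) follows. The same formula gives (ii), because every tensor in a space spanned by divisor classes is algebraic, and blowing up adds only such a space.

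For (iii), the map $u\mapsto c(u)^2$ is a morphism of varieties $O(H)\to C(H)$, equivariant for $O(H)$. As $O(H)$ is reductive, it extends to an equivariant polynomial map on $\mathrm{End}(H)$. By the first fundamental theorem of invariant theory, such a map is a linear combination of maps built from $u$ and the form by the operations of (2.1.1). Thus $c(\varphi)^2$ is always algebraic. Since $c(\pm\varphi^j)$ is $c(\pm\varphi)\,c(\varphi)^{j-1}$ up to sign, (iii) follows.

For (iv), multiplication by a constant does not change the surface over $\kb$, and it replaces $\varphi$ by $\pm\varphi$ on the anti-invariant part of $H(S)$, which is admissible. Exchanging $x$ and $t$ identifies $S(f,g)$ birationally with $S(g,-f)$.\eop

\stm{2.2.3. Proposition.} {\sl Suppose that $S$ has {\rm(P)}, and put $H=H(S)$ and $s=\dim H^\varphi$. Then the line $\bigwedge^sH^\varphi$ is spanned by an algebraic tensor, and $s\ne\mathrm{rank}\,\mathrm{NS}(S)+1$.}

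\pf Put $c=c(-\varphi)$. By (2.1.3) and (2.1.4),
$$i_{v-\varphi v}\,c=(v+\varphi v)\wedge c\qquad\text{for all }v\in H.$$
Let $c_0$ be the non-zero component of $c$ of lowest degree. It is algebraic. Comparing degrees gives $i_{v-\varphi v}c_0=0$ for all $v$. As $((1-\varphi)H)^\perp=H^\varphi$, this says that $c_0\in\bigwedge H^\varphi$. For $v\in H^\varphi$ the identity gives $v\wedge c_0=0$. Hence $c_0$ spans $\bigwedge^sH^\varphi$.

The subspace $D=\mathrm{NS}(S)\otimes\Lambda$ of $H^\varphi$ is non-degenerate, and it contains every algebraic vector of $H^\varphi$. Suppose $\dim D=s-1$. Contracting $c_0$ with the vectors of a basis of $D$ gives a non-zero algebraic vector in $H^\varphi\cap D^\perp$. This is a contradiction.\eop

\chap{Chapter 3. Parabolic bundles and matrix factorizations}

\medskip
In this chapter we work over $\kb$. The polynomial $f$ is as in (1.3.4), $\alpha$ runs over its roots, $\tau$ is the coordinate on $\PP^1$, and $\cO(r)$ means $\cO(r\infty)$.

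\sect{3.1. The sheaves $K_d$}

A \emph{parabolic bundle} is a vector bundle $\cE$ of rank $N$ on $\PP^1$ with a line $\ell_\alpha\subset\cE_\alpha$ for each $\alpha$. Homomorphisms are required to respect these lines.

\stm{3.1.1. Lemma.} {\sl For each integer $d$ there is, up to isomorphism, exactly one indecomposable parabolic bundle $\cE_d$ of degree $d$. Every decomposable parabolic bundle has a direct summand of rank one.}

\pf We use Crawley-Boevey's theorem [4, \S1, Corollary]: in each degree, an indecomposable bundle with flags of given dimensions exists exactly when the dimension vector is a root of the associated star-shaped graph, and it is unique if the root is real.

Consider rank $r$ with lines at $s$ points. The Tits form takes the value
$$r^2+s-rs=1+(r-1)(r+1-s).$$
It is at most $1$ on roots. So an indecomposable summand of rank $r\ge2$ carries at least $r+1$ lines. There are only $N+1$ lines, so if there is no summand of rank one, there is only one summand. The vector $(N;1,\dots,1)$ is a real root, being the reflection of $(1;1,\dots,1)$ at the central vertex.\eop

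\para{3.1.2} Let $\cB$ be the stack of parabolic bundles together with a non-zero vector $\delta\in\det\cE_\infty$. Let $\mathrm{act}:\Gm\times\cB\to\cB$ be the action that scales $\delta$. For a variety $Z$, call a constructible complex $K$ on $\cB\times Z$ \emph{odd} if $\mathrm{act}^*K\cong\chi\boxtimes K$, where $\chi$ is the quadratic Kummer sheaf on $\Gm$.

The group $\mathrm{Aut}(\cE_d)$ is the product of the scalars and a connected unipotent group $G_d$, and a scalar $\lambda$ multiplies $\delta$ by the square $\lambda^N$. So the locally closed substack $\{\cE\cong\cE_d\}$ of $\cB$ is the classifying stack of $\mu_N\times G_d$, and $\chi(\delta)$ descends to it. Let $K_d$ be the extension by zero of this rank one sheaf. Tensoring with $\cO(1)$ identifies $K_d$ with $K_{d+N}$.

\stm{3.1.3. Lemma.} {\sl The functor $E\mapsto K_d\boxtimes E$ is an equivalence from complexes on $Z$ to odd complexes on $\cB\times Z$ supported in degree $d$.}

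\pf If $\cE$ has a summand of rank one, scaling that summand scales $\delta$ with weight one. The orbit map $\Gm\to\cB$ is then constant. An odd complex pulled back along it is both constant and a multiple of $\chi$, so it is zero. By Lemma 3.1.1, an odd complex in degree $d$ is therefore supported on $\{\cE\cong\cE_d\}$. As $G_d$ is connected and unipotent, complexes on the product of this substack with $Z$ are complexes on $Z$ graded by the characters of $\mu_N(\kb)$. Oddness selects the quadratic character.\eop

\sect{3.2. Hecke eigenvalues}

\para{3.2.1} For a complex $K$ on $\cB$, let $T^+K$ be the complex on $\cB\times U$ whose stalk at $(\cE,t)$ is the cohomology of $K$ on the projective space of bundles $\cE'\supset\cE$ with $\cE'/\cE$ of length one at $t$. Here $\cE'$ inherits the lines and $\delta$ from $\cE$. Define $T^-K$ in the same way with $\cE'\subset\cE$, and write $T_t^\pm$ for the fibres at $t$. These functors preserve oddness. By Lemma 3.1.3,
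$$T^\pm K_{d\pm1}=K_d\boxtimes V_d^\pm$$
for certain complexes $V^\pm_d$ on $U$.

\para{3.2.2} Put $R=k[x]/(f)$, with trace $\Tr$ and norm $\Nm$. We use the same letter for its scalar extensions, and write $1_\alpha$ for the idempotent at $\alpha$. We claim that
$$\cE_0=(R/k)\otimes\cO,\qquad\cE_{-1}=\ker\big(R\otimes\cO\to\cO(1),\ v\mapsto\Tr((\tau-x)v)\big),$$
with $\ell_\alpha$ spanned by $1_\alpha$ in both cases.

Every map from the second bundle to a trivial bundle extends uniquely to $R\otimes\cO$. So an endomorphism of the second bundle is multiplication by an element of $R$ which preserves the line spanned by $\tau-x$, and it is a scalar. An endomorphism of the first bundle fixes $N+1$ lines in general position, and it is a scalar too. This proves the claim. The stack of parabolic bundles is smooth of dimension $-N^2+m(N-1)=-1$, so $\cE_0$ and $\cE_{-1}$ are open points of it. Both are defined over $k$.

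In the same way, every homomorphism $\cE_{-1}\to\cE_0$ is multiplication by an element of $R$. If it is invertible at each $\alpha$, then it has the form $\phi_z:v\mapsto v/z$ with $z\in R^*$. For suitable volume forms over $k$, its determinant is $\Tr((\tau-x)z)/\Nm z$. Up to scalars, the injections $\cE_{-1}\to\cE_0$ with cokernel at a point $t\in U$ are therefore parametrized by
$$Y=\{z\in R^*:\ \Tr z=1,\ \ t=\Tr(xz)\in U\},\qquad\det\phi_z=\frac{\tau-t}{\Nm z}.\leqno(3.2.3)$$
Hence $V^+_{-1}\cong V_0^-\cong Rt_!\,\chi(\Nm z)$.

\para{3.2.4} By Lagrange interpolation, the points of $Y$ over $t$ are the elements
$$z=\frac{f(t)\,P(x)}{P(t)\,(t-x)\,f'(x)},$$
where $P$ is a polynomial of degree at most $N-1$, taken up to scalars, which vanishes neither at $t$ nor at any $\alpha$. So $Y$ is the $(N-1)$th symmetric power over $U$ of $\PP^1\setminus\{f(x)(x-t)=0\}$. Modulo squares, $\Nm z$ is a constant times $\prod_{P(\xi)=0}f(\xi)(\xi-t)$. Since $N-1$ is odd, we may scale $f$ by an element of $k^*$ to make this constant $1$, and we do so. The K\"unneth formula now gives
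$$Rt_!\,\chi(\Nm z)\cong\textstyle\bigwedge^{N-1}V[1-N]\cong V[1-N].$$

\stm{3.2.5. Proposition.} {\sl Every $V_d^\pm$ is isomorphic to a shift of $V$.}

\pf Modifications at distinct points commute. Applying $T^+T^-\cong T^-T^+$ to $K_d$ shows that $V^+_d\boxtimes V^-_{d+1}$ is independent of $d$ off the diagonal of $U\times U$. Taking $d=-1$, it is a shift of $V\boxtimes V$ there. Fix one of the two variables. We see that $V_d^+$ and $V^-_{d+1}$ are each a shift of a sum of copies of $V$ on the complement of any point, hence on $U$. Their ranks have product $N^2$, so each is one copy.\eop

\medskip
We fix these isomorphisms. Each is unique up to a scalar.

\sect{3.3. An Euler characteristic}

\para{3.3.1} Let $G$ be a squarefree polynomial of degree $2r>0$, coprime to $f$. Let $w\in R$ be one of the $2^m$ square roots of $G$ modulo $f$. For $d=0,-1$, let $\cM_d(G,w)$ be the variety of maps
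$$M:\cE_d\to\cE_d(r)\qquad\text{with}\qquad M^2=G(\tau),\qquad M|_{\ell_\alpha}=w(\alpha)\ \text{ for all }\alpha.$$

\stm{3.3.2. Proposition.} {\sl We have $\sum_w\eu\cM_0(G,w)=\pm2^{Nr+1}$.}

\pf \emph{Step 1: an involution.} Let $\cH_G$ be the variety of homomorphisms $M:\cE_0\to\cE_0(r)$, up to scalars, with cokernel isomorphic to $(\cO/G)^a$. It is open in the product of the Grassmannians $\mathrm{Gr}(a,N)$ of modifications of $\cE_0$ at the roots of $G$. Let $T_G$ be the Hecke functor for these modifications. Then $T_GK_{Nr}=K_0\otimes E_G$, where
$$E_G=H^*_c\big(\cH_G,\chi(\det M/(-G)^a)\big).$$
The involution $\iota:M\mapsto GM^{-1}$ of $\cH_G$ lifts to the double cover $s^2=\det M/(-G)^a$ by $s\mapsto s^{-1}$. Let $\theta(G)=\str(\iota\,|\,E_G)$.

A fixed point of $\iota$ in $\cH_G$ has exactly two representatives $\pm M$ with $M^2=G$. For these $\det M=(-G)^a$, so $s=\pm1$ and both points above it are fixed. Such an $M$ acts on each $\ell_\alpha$ by a square root of $G(\alpha)$. By (1.2.1),
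$$\theta(G)=\eu(\cH_G^\iota)=\tfrac12\sum_w\eu\cM_0(G,w).$$

\emph{Step 2: if $G=G'G''$ with factors of even degree, then $\theta(G)=\pm\theta(G')\theta(G'')$.} Consider the two open immersions $\cH_{G'}\times\cH_{G''}\to\cH_G$ given by
$$j_1(M',M'')=M''M',\qquad j_2(M',M'')=M'M''.$$
Extension by zero along them gives isomorphisms $j_{1!},j_{2!}:E_{G'}\otimes E_{G''}\to E_G$. Indeed these are the maps on eigenvalues induced by $T_{G'}T_{G''}\cong T_G\cong T_{G''}T_{G'}$.

We claim that $j_{1!}^{-1}j_{2!}$ is a scalar. Up to shift, the kernel of $T_{G'}$ is a direct summand of the kernel of $\prod_{G'(\beta)=0}(T^+_\beta)^a$, because $\bigwedge^a$ is a summand of the $a$th tensor power of the standard representation [16]. The same holds for $G''$, and the commutation isomorphism at disjoint sets of points is natural in the kernels. So $j_{1!}^{-1}j_{2!}$ is the restriction to a summand of the corresponding automorphism for two blocks of functors $T^+$. Now let the points in the two blocks vary, keeping the blocks disjoint. By Proposition 3.2.5 we obtain an automorphism of $V\boxtimes\dots\boxtimes V$ on a dense open subset of $U^{Nr}$. This local system is irreducible, which proves the claim.

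We have $\iota\circ j_1=j_2\circ(\iota\times\iota)$, and the lifts to the double covers agree up to a sign, as $\cH_G$ is irreducible. So $\iota$ acts on $E_G$ as a scalar multiple of $\iota\otimes\iota$. Both are involutions, so the scalar is $\pm1$.

\emph{Step 3: if $r=1$, then $\eu\cM_0(G,w)=1$ for every $w$.} Write $G=uv$ with $u,v$ linear, and $M=uM_1+vM_2$. The equation $M^2=G$ says that $M_1^2=M_2^2=0$ and $M_1M_2+M_2M_1=1$. So $M$ is a decomposition
$$R/k\cong B\otimes\kb^{\,2},\qquad M=1\otimes\begin{pmatrix}0&u\\v&0\end{pmatrix},\qquad\dim B=a.$$
The condition at $\alpha$ says that $1_\alpha=b_\alpha\otimes(1,s_\alpha)$ with $b_\alpha\in B$, where $s_\alpha=w(\alpha)/u(\alpha)$. The $s_\alpha$ are distinct, since $s_\alpha^2=v(\alpha)/u(\alpha)$. Thus $\cM_0(G,w)$ classifies tuples $(B,(b_\alpha))$ such that the vectors $b_\alpha\otimes(1,s_\alpha)$ span $B\otimes\kb^{\,2}$ and have sum zero.

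Evaluation at the $b_\alpha$ embeds the dual of $B$ in $\{(y_\alpha):\sum y_\alpha=\sum s_\alpha y_\alpha=0\}$. The formula $y_\alpha=P(s_\alpha)/\prod_{\alpha'\ne\alpha}(s_\alpha-s_{\alpha'})$ identifies this space with the polynomials $P(s)$ of degree at most $2a-2$. So $\cM_0(G,w)$ is the variety of $a$-dimensional spaces $L$ of such polynomials with $L\cap sL=0$, this being the spanning condition. The group $\Gm$ acts by scaling $s$. The only fixed point is the span of $1,s^2,\dots,s^{2a-2}$. Hence the Euler characteristic is $1$.

By Steps 1 and 3, $\theta(G)=2^N$ when $r=1$. By Step 2, $\theta(G)=\pm2^{Nr}$ in general.\eop

\chap{Chapter 4. The spin module}

\sect{4.1. Statement of the main theorems}

\para{4.1.1} Throughout this chapter, let

\medskip
$f,g_1,g_2$ be pairwise coprime squarefree polynomials over $k$ of odd degree, with $\deg f\ge3$;

$G=g_1g_2$, of degree $2r$;

$w\in k[x]/(f)$ be a square root of $G$, assumed to exist;

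$X=U\setminus\{G=0\}$, assumed to have a $k$-rational point $t_0$;

$\cL_i=V\otimes\chi(g_i)$, $H_i=H(f,g_i)$ and $H=H_1\perp H_2$.

\medskip
By (1.3.6), $\dim H=2N(r-1)+2$. We normalize $f$ as in (3.2.4). Multiplying $g_1,g_2,w$ by a common constant, we assume that $g_1(\tau)=\prod_\beta(\beta-\tau)$, where $\beta$ runs over the roots of $g_1$. In (4.2.1) we define a rank one sheaf $\epsilon$ on $\cM_0(G,w)$, attached to an \'etale double cover.

\stm{4.1.2. Theorem.} {\sl The graded space $\Sigma=H^*_c(\cM_0(G,w),\epsilon)$ has an action of $C^+(H)$ which preserves degrees and is compatible with Frobenius. For every $j\ge0$, the linear form
$$c\mapsto\str(\varphi^jc\,|\,\Sigma)$$
on $C^+(H)$ is given by pairing with an algebraic element.}

\stm{4.1.3. Theorem.} {\sl For every odd pair $(f,g)$ over $k$, the surface $S(f,g)$ has property {\rm(P)}.}

\medskip
Theorem 4.1.2 is proved in \S4.5 and Theorem 4.1.3 in \S5.2. In \S\S4.2--4.4 we work over $\kb$.

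\sect{4.2. The operators $e_d$}

\para{4.2.1} Let $\cM$ be the stack of objects $\cE$ of $\cB$ together with a map $M:\cE\to\cE(r)$ such that $M^2=G$ and $M|_{\ell_\alpha}=w(\alpha)$. Such an $\cE$ is the direct image of a vector bundle of rank $a$ on the smooth double cover $\sqrt G$ of $\PP^1$, with a line at each point $(\alpha,w(\alpha))$. So $\cM$ is smooth, and so are the varieties $\cM_0(G,w)$ and $\cM_{-1}(G,w)$.

The vector $\delta$ determines a generator $\mathrm{vol}$ of $\det\cE$ over $\mathbb A^1$, by the condition that $\tau^{\deg\cE}\mathrm{vol}$ has value $\delta$ at infinity. At a root $\beta$ of $g_1$, the kernel of $M$ on $\cE_\beta$ equals its image. Choose a basis $b_1,\dots,b_a$ of a complement and write
$$b_1\wedge\dots\wedge b_a\wedge Mb_1\wedge\dots\wedge Mb_a=D_\beta\cdot\mathrm{vol}.$$
Another choice multiplies $D_\beta$ by the square of a determinant. So $\epsilon=\chi(\prod_\beta D_\beta)$ is a well defined sheaf on $\cM$, and it is defined over $k$. Since $\deg g_1$ is odd, $\epsilon$ transforms by $\chi$ when $\delta$ is scaled.

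\para{4.2.2} Suppose that $\cE\subset\cE'$ are both $M$-stable, with quotient of finite length supported at the points $t_1,\dots,t_n$ of $X$, counted with multiplicity. Then $D'_\beta=D_\beta\prod_j(\beta-t_j)$. Also $\prod_jG(t_j)$ is the square of $\det(M\,|\,\cE'/\cE)$. For both $i=1$ and $i=2$ we therefore have isomorphisms
$$\epsilon(\cE')\cong\epsilon(\cE)\otimes\chi\big(g_i(t_1)\cdots g_i(t_n)\big),$$
compatible with composition of inclusions.

\para{4.2.3} For a complex $K$ on $\cB$, put $\Pi(K)=H^*_c(\cM,\epsilon\otimes K)$, and put $\Sigma_d=\Pi(K_d)$. These spaces are finite-dimensional, and $\Sigma_{d+N}\cong\Sigma_d$. The sheaf $\epsilon\otimes K_d$ is invariant under scaling of $\delta$, so $\mu_N$ acts trivially on it. Hence
$$\Sigma_d=H^*_c(\cM_d(G,w),\epsilon)\qquad\text{for }d=0,-1.$$

Consider the stack of triples $(\cE,M,\cE')$ with $(\cE,M)\in\cM$ and $\cE'\supset\cE$ a modification of length one at a point $t\in X$. By Proposition 3.2.5, its compactly supported cohomology with coefficients in $\epsilon(\cE)\otimes\chi(g_i(t))\otimes K_{d+1}(\cE')$ is $\Sigma_d\otimes H^*_c(X,\cL_i)$, up to shift.

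Restrict to the closed substack where $\cE'$ is $M$-stable. By (4.2.2), the sheaf there is the inverse image of $\epsilon\otimes K_{d+1}$ under the map $(\cE,M,\cE')\mapsto(\cE',M)$. This map is smooth: its fibres are $\PP^{a-1}$-bundles over the double cover of $X$. Integrate along it. We obtain linear maps
$$e_d(v):\Sigma_d\to\Sigma_{d+1},\qquad v\in H^1_c(X,\cL_1)\oplus H^1_c(X,\cL_2),$$
which depend linearly on $v$ and are homogeneous of a degree depending only on $d$.

This construction is natural in the complex on $\cB$. So a composite of such operators is given by restriction to the locus of $M$-stable chains, followed by integration along the map to the last bundle.

\sect{4.3. The operators $u_d^\pm$}

\para{4.3.1} For $t\in X$, let $T_t^{\pm2}$ be the Hecke functor for modifications whose quotient has length two and is killed by $\tau-t$. Restriction to such modifications, followed by integration over the $\PP^1$ of intermediate bundles, gives a map from $T_t^\pm T_t^\pm$ to a shift of $T^{\pm2}_t$. It is split surjective, since this $\PP^1$-bundle is a divisor whose normal bundle has degree $-2$ on the fibres.

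Among these modifications of $(\cE,M)$, consider the $M$-stable ones for which $M$ has two distinct eigenvalues on the quotient. They form a closed substack, which is a $\PP^{a-1}\times\PP^{a-1}$-bundle over $\cM$ by either projection. The two inverse images of $\epsilon$ agree on it, by (4.2.2). Restriction and integration give natural maps $\Pi(T_t^{\pm2}K)\to\Pi(K)$, and hence maps
$$\Sigma_d\otimes V_t\otimes V_t\to\Sigma_{d\pm2}.$$
As $t$ varies, these form a map of local systems on $X$. Since $V$ is irreducible, it has the form $s\otimes y\mapsto\omega(y)\,u^\pm_d(s)$ for a linear map $u_d^\pm:\Sigma_d\to\Sigma_{d\pm2}$.

\stm{4.3.2. Lemma.} {\sl The composite $u^-_{d+2}u^+_d$ is multiplication by a non-zero scalar.}

\pf Let $\Omega$ be the smooth projective variety of chains $\cE\subset\cE'\supset\cE''$ which defines $T_t^{+2}T_t^{-2}$ at $\cE$. It contains $\mathrm{Gr}(2,N)$ as the locus $\cE''=\cE$. The Gysin map of this inclusion is a morphism from $K_d$ to a shift of $T_t^{+2}T_t^{-2}K_d$. By Lemma 3.1.3 it is given by a vector in the eigenvalue, and by (4.3.1) this vector lifts to some $y\in V_t^{\otimes4}$. So the composite
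$$\Pi(K_d)\to\Pi(T_t^{+2}T_t^{-2}K_d)\to\Pi(T_t^{-2}K_d)\to\Pi(K_d)\leqno(4.3.3)$$
is $(\omega\otimes\omega)(y)\,u^-_{d+2}u^+_d$. It is enough to show that (4.3.3) is multiplication by $a$.

Let $\Omega_M\subset\Omega$ be the locus where both steps are of the kind used in (4.3.1). It meets $\mathrm{Gr}(2,N)$ cleanly in $P=\PP^{a-1}\times\PP^{a-1}$, and on $P$ the first and last bundles agree. So (4.3.3) is multiplication by the degree of the top Chern class of the excess bundle on $P$.

Let $W$ and $Q$ be the tautological subbundle and quotient on $\mathrm{Gr}(2,N)$. On $P$ they split into $M$-eigenspaces $W_1\oplus W_2$ and $Q_1\oplus Q_2$. The normal bundle of $\mathrm{Gr}(2,N)$ in $\Omega$ is $\Hom(Q,W)$, and that of $P$ in $\Omega_M$ is $\Hom(Q_1,W_1)\oplus\Hom(Q_2,W_2)$. So the excess bundle is $\Hom(Q_1,W_2)\oplus\Hom(Q_2,W_1)$. If $h_1,h_2$ are the hyperplane classes, its top Chern class is
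$$\Big(\sum_{j=0}^{a-1}h_1^jh_2^{a-1-j}\Big)^2=a\,h_1^{a-1}h_2^{a-1}.$$
This has degree $a$.\eop

\sect{4.4. The Clifford relation}

\stm{4.4.1. Proposition.} {\sl For each $d$ there are $\lambda_1,\lambda_2\in\Lambda^*$ such that, for all $v=v_1+v_2$ with $v_i\in H^1_c(X,\cL_i)$,
$$e_{d+1}(v)\,e_d(v)=\big(\lambda_1\langle v_1,v_1\rangle+\lambda_2\langle v_2,v_2\rangle\big)\,u^+_d.$$}

\pf We may assume $\Sigma_d\ne0$. Let $\widetilde\cQ$ be the stack of chains $\cE\subset\cE'\subset\cE''$ with steps of length one at $t_1,t_2\in X$, where $(\cE,M)\in\cM$. Let $\nu:\widetilde\cQ\to\cQ$ be the map which forgets $\cE'$. Then $\widetilde\cQ$ is the divisor $b\wedge\tau b=0$ in the $\PP^1$-bundle over $\cQ$ of lines $\langle b\rangle\subset H^0(\cE''/\cE)$. The trace map $\nu_*:R\nu_*\Lambda\to\Lambda$ is the Gysin map of this divisor followed by integration, and $\nu_*\nu^*=2$.

For $s\in\Sigma_d$, $v\in H^1_c(X,\cL_i)$ and $v'\in H^1_c(X,\cL_j)$, we regard $s\otimes v\otimes v'$ as a class on $\widetilde\cQ$ with coefficients in $\epsilon(\cE)\otimes\chi(g_i(t_1)g_j(t_2))\otimes K_{d+2}(\cE'')$. Let $Z\subset\widetilde\cQ$ be the locus where $\cE'$ and $\cE''$ are $M$-stable. Write $[Z]$ for restriction to $Z$ followed by integration along the map to $(\cE'',M)$. Then
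$$e_{d+1}(v')e_d(v)s=[Z](s\otimes v\otimes v').$$

\emph{Step 1: exchanging the two steps.} Over $t_1\ne t_2$, exchanging the order of the modifications is an involution of $\widetilde\cQ$ which preserves $Z$. It induces an isomorphism between $V\boxtimes V$ and its inverse image under $(t_1,t_2)\mapsto(t_2,t_1)$. By irreducibility this is a scalar multiple of the standard one, so it extends over the diagonal. It therefore acts on our classes by
$$\sigma(s\otimes v\otimes v')=\kappa\,s\otimes v'\otimes v,$$
where $\kappa$ is independent of $i$ and $j$.

When $i=j$, the coefficient sheaf comes from $\cQ$, and we have $\nu^*\nu_*=1+\sigma$. Indeed both sides are induced by endomorphisms of the direct image of $V\boxtimes V$ on the symmetric square of $X$. They agree off the diagonal, and this sheaf has no sections supported on the diagonal.

\emph{Step 2: the case $i=j$.} Let $Z_2\subset\cQ$ be the locus where $\cE''$ is $M$-stable. Over $(\cE'',M)$ it is a scheme of quotients of length two of a bundle of rank $a$ on a smooth curve. So it is smooth of relative dimension $2a$.

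Let $W\subset\nu^{-1}(Z_2)$ be the locus where $t_1=t_2$ and $M$ has distinct eigenvalues on $\cE''/\cE$, with $\cE'$ arbitrary. At every other point of $Z_2$, all intermediate bundles are $M$-stable. Near $W$, in a basis of eigenvectors of $M$, the equation $b\wedge\tau b=0$ reads $(x_1-x_2)b_1b_2=0$, where $x_1,x_2$ are the eigenvalues of $\tau$. Hence $\nu^{-1}(Z_2)$ is the divisor $Z+W$, and
$$[Z]+[W]=[Z_2]\circ\nu_*.\leqno(4.4.2)$$

The operator $[W]$ restricts to the diagonal, applies the map of (4.3.1), and integrates over $X$. Since $v\cup v'$ lies in the top degree $H^2_c(X,V\otimes V)$, only the induced map of local systems matters. Thus
$$[W](s\otimes v\otimes v')=-\lambda_i\langle v,v'\rangle\,u_d^+(s)\leqno(4.4.3)$$
for a constant $\lambda_i\ne0$.

The map $\nu$ contracts the projective lines of $W$, so $[W]\circ\nu^*=0$. By Step 1, $(1+\kappa)\langle v,v\rangle u_d^+=0$ for all $v$. The pairing is non-zero by (1.3.6), and $u^+_d\ne0$ by Lemma 4.3.2. Hence $\kappa=-1$. It follows that $\nu_*(s\otimes v\otimes v)=0$. Now (4.4.2) and (4.4.3) give $e_{d+1}(v)e_d(v)=\lambda_i\langle v,v\rangle u_d^+$.

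\emph{Step 3: the case $i\ne j$.} The local monodromy of $\cL_1\otimes\cL_2$ at a root of $G$ is $-1$, so $H^2_c(X,\cL_1\otimes\cL_2)=0$. Therefore $v\otimes v'$ comes from a class with compact support off the diagonal. There the involution of Step 1 preserves $Z$, the isomorphisms (4.2.2), and the map to $(\cE'',M)$. Since $\kappa=-1$, we get $e_{d+1}(v')e_d(v)=-e_{d+1}(v)e_d(v')$. So the cross terms cancel.\eop

\sect{4.5. Proof of Theorem 4.1.2}

\para{4.5.1} For $v\in H$, put
$$\gamma(v)=e_{-1}(v):\Sigma_{-1}\to\Sigma_0,\qquad\gamma'(v)=u^-_1e_0(v):\Sigma_0\to\Sigma_{-1}.$$
By Proposition 4.4.1 and Lemma 4.3.2, we may rescale both maps by one constant on $H_1$ and one on $H_2$ so that $\gamma'(v)\gamma(v)=\langle v,v\rangle$.

The same two results show that $e_d(v)$ is injective for general $v$, for every $d$. By periodicity all the $\Sigma_d$ have the same dimension. So $\gamma(v)\gamma'(v)=\langle v,v\rangle$ for non-isotropic $v$, and hence for all $v$. Thus $\Sigma_{-1}\oplus\Sigma_0$ is a $C(H)$-module. The even part acts on $\Sigma=\Sigma_0$ by $vv'\mapsto\gamma(v)\gamma'(v')$, and this action preserves degrees. It remains to show that it is given by correspondences over $k$.

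\para{4.5.2} We use Voevodsky's category of geometric motives over $k$ with rational coefficients ([21], [3]). It is rigid and pseudo-abelian. Its $l$-adic realization is a tensor functor. For smooth $Z$ one has $\Hom(M(Z),\mathbb Q(n)[2n])=\mathrm{CH}^n(Z)_{\mathbb Q}$, compatibly with cycle classes.

By Poincar\'e duality, $H^*_c(Z)$ is the realization of $M(Z)(-\dim Z)[-2\dim Z]$. Cohomology with coefficients in the sheaf of a double cover is the realization of a direct summand of such a motive. Call a map between these spaces \emph{geometric} if it is a $\Lambda$-linear combination of realizations of morphisms, allowing a twist by $(n)[2n]$. Direct images along morphisms of smooth varieties are geometric, and so are inverse images along projective morphisms. So is $\varphi$, which is a multiple of the direct image along the Frobenius endomorphism.

Suppose $\Phi:\Sigma\otimes H^*_c(Z)\to\Sigma$ is geometric. Taking the trace over the first factor in the category of motives, we find that $z\mapsto\str\Phi(\,\cdot\otimes z)$ is the pairing with an algebraic class on $Z$.

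\para{4.5.3} Replace $X$ by $X\setminus\{t_0\}$ in the definition of $e_d$; this does not change $H$ or the maps $e_d(v)$ for $v\in H$. Let $\cC_i$ be the family of curves for $(f,g_i)$ over this open set, and let $Y'$ be the part of $Y$ over it. The map
$$H^1_c(X\setminus\{t_0\},\cL_i)\to H^N_c\big(Y',\chi(g_i(t)\Nm z)\big)$$
given by (3.2.4) is geometric, as we now show.

Pull back from $\cC_i$ to the fibre power $\cC_i^{\,a}$ by the first projection. Push forward to $\cC_i^{N-1}$ by
$$(P_1,\dots,P_a)\mapsto(P_1,P_2,P_2,\dots,P_a,P_a).$$
Project to the summand which is anti-invariant under each of the $N-1$ involutions. By the Gysin triangles, this summand is unchanged when the fixed loci of the involutions are removed. Finally push forward to the double cover of $Y'$. On local systems this is the exterior product with the $(a-1)$th power of the symplectic tensor, $\cL_i\to\bigwedge^{N-1}\cL_i$. It is an isomorphism, so it is a multiple of the one we fixed.

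The same holds on the fibre $Y_{t_0}$. In particular the class of the diagonal gives a geometric vector $y_0\in H_c^{N-1}(Y_{t_0},\chi(\Nm z))^{\otimes2}=V_{t_0}\otimes V_{t_0}$ with $\omega(y_0)\ne0$.

\para{4.5.4} By (3.2.3), the operator $e_{-1}$ is restriction from $\cM_{-1}(G,w)\times Y'$ to the closed subvariety where $\phi_zM\phi_z^{-1}$ has no pole, followed by integration along the smooth map from this subvariety to $\cM_0(G,w)$. The double covers are matched over $k$ by (3.2.3) and (4.2.2). So $\gamma$ is geometric.

The operator $u_1^-e_0$ is defined by chains which go up once at $t$ and then down twice at $t_0$. Exchange the first two steps. This changes the identification of the eigenvalue only by a scalar, since $V\boxtimes V$ is irreducible. The new chains pass through the degrees $0,-1,0,-1$. So, up to a non-zero scalar, $u_1^-e_0$ is computed as follows. Tensor with $y_0$ to get a class on
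$$\cM_0(G,w)\times Y_{t_0}\times Y'\times Y_{t_0}=\{(M,z_1,z_2,z_3)\}.$$
Put $\psi=\phi_{z_3}^{-1}\phi_{z_2}\phi_{z_1}^{-1}$. Restrict to the closed subvariety where $\psi M\psi^{-1}$ has no pole and $M$ has trace zero on the quotient of length two at $t_0$. Then integrate along the smooth map from this subvariety to $\cM_{-1}(G,w)$. All of this is defined over $k$, so $\gamma'$ is geometric.

\para{4.5.5} Geometric maps commute with Frobenius up to a Tate twist. So $\varphi\,\gamma(v)\gamma'(v')\,\varphi^{-1}$ is a fixed multiple of $\gamma(\varphi v)\gamma'(\varphi v')$. Taking $v=v'$ shows that the multiple is $1$. Thus the action is compatible with Frobenius.

By (4.5.2), the multilinear form
$$(v_1,\dots,v_{2n})\mapsto\str\big(\varphi^j\gamma(v_1)\gamma'(v_2)\cdots\gamma(v_{2n-1})\gamma'(v_{2n})\,\big|\,\Sigma\big)$$
is the pairing with an algebraic class on $(\cC_1\sqcup\cC_2)^{2n}$. Take closures of the cycles in $(S(f,g_1)\sqcup S(f,g_2))^{2n}$ and project to $\bigwedge^{2n}H$. This gives the required algebraic element.\eop

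\chap{Chapter 5. Proofs of the main theorems}

\sect{5.1. Traces of Frobenius on the spin module}

\stm{5.1.1. Proposition.} {\sl In the situation of {\rm(4.1.1)}, suppose that $\eu\cM_0(G,w)=\pm2^{N(r-1)}$. Then $H=H_1\perp H_2$ has property {\rm(P)}.}

\pf Let $\Delta^+,\Delta^-$ be the half-spin modules. They have dimension $2^{N(r-1)}$, and $C^+(H)=\mathrm{End}(\Delta^+)\times\mathrm{End}(\Delta^-)$. Let $\pi_+,\pi_-$ be the central idempotents. By Theorem 4.1.2,
$$\Sigma=\Delta^+\otimes B^+\ \oplus\ \Delta^-\otimes B^-$$
for graded vector spaces $B^\pm$. Let $n_\pm$ be their Euler characteristics. By (1.2.1) and the hypothesis, $n_++n_-=\pm1$. We choose the labels so that $n_+$ is odd and $n_-$ is even.

Define $\theta_j\in C^+(H)$ by
$$\str(\varphi^jc\,|\,\Sigma)=\mathrm{tr}(\theta_jc\,|\,\Delta^+\oplus\Delta^-)\qquad\text{for all }c\in C^+(H).$$
The trace form on the right is the natural form on $\bigwedge H$, multiplied by a non-zero constant in each degree. So every $\theta_j$ is algebraic, by Theorem 4.1.2.

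We have $\theta_0=n_+\pi_++n_-\pi_-$ and $n_+\ne n_-$. So $\pi_+$ and $\pi_-$ are algebraic. Also $\theta_0$ is fixed by Frobenius. So $\varphi$ does not exchange $\pi_+$ and $\pi_-$, that is, $\det(\varphi\,|\,H)=1$.

Therefore $c=c(\varphi)$ is even, and $c^{-1}\varphi$ commutes with $C^+(H)$ on $\Sigma$. It acts through graded automorphisms $\varphi_\pm$ of $B^\pm$, and
$$\theta_j\pi_+=\str(\varphi_+^j)\,c^j\pi_+.$$
Suppose that $\str(\varphi_+^j)=0$ for all odd $j>0$. By the Vandermonde determinant, $\lambda$ and $-\lambda$ then have the same virtual multiplicity as eigenvalues of $\varphi_+$, for every $\lambda$. This would make $n_+$ even. So $c^j\pi_+$ is algebraic for some odd $j>0$.

Let $(v_i)$ be an orthonormal basis of $H$. By (2.1.4),
$$\sum_i\varphi^j(v_i)\,c^j\pi_+\,v_i=c^j\sum_iv_i\pi_+v_i=(\dim H)\,c^j\pi_-.$$
The left side is algebraic by (2.1.1). Hence $c(\varphi^j)=\pm c^j$ is algebraic. So is $c(-\varphi^j)$, which is a multiple of $c^j(\pi_+-\pi_-)$. Lemma 2.2.2(iii) completes the proof.\eop

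\sect{5.2. Proof of Theorem 4.1.3}

We use induction on $\deg f+\deg g$, over all finite fields of characteristic $p$ at once. By Lemma 2.2.2(iv) we may assume that $m=\deg f\le\deg g$. If $m=1$, then $S(f,g)$ is a conic bundle with a section. It is rational and so has (P).

Suppose $m\ge3$. Put $g_1=g$, and normalize $f$ and $g_1$ as in (4.1.1); this is allowed by Lemma 2.2.2(iv). Consider the affine quadric
$$Q=\big\{w\in R:\ \Tr\big(w^2/(g_1f')\big)=0\big\}.$$
It is defined by a non-degenerate quadratic form in $m\ge3$ variables, so it is geometrically irreducible.

For $w\in R$, let $g_2$ be the polynomial of degree less than $m$ which represents $w^2/g_1$. By Lagrange interpolation, $w\in Q$ exactly when $\deg g_2\le m-2$. So $w\mapsto g_2$ is a finite surjective map from $Q$ to the space of polynomials of degree at most $m-2$. Its fibre over $g_2$ consists of all the square roots of $g_1g_2$ modulo $f$.

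On a dense open subset of $Q$, the polynomial $g_2$ is squarefree, has degree $m-2$ and is coprime to $fg_1$. There the function $w\mapsto\eu\cM_0(g_1g_2,w)$ is constructible. So it is constant on a smaller dense open subset $Q^\circ$, which we may take to be a union of fibres. Each of these fibres has $2^{N+1}$ points. By Proposition 3.3.2, the constant value is $\pm2^{N(r-1)}$, where $2r=\deg g_1+m-2$.

By the Lang-Weil estimate, there is an extension $k'/k$ of odd degree over which $Q^\circ$ has a point $w$ and the corresponding curve $X$ has a point. By Proposition 5.1.1, $H(f,g_1)\perp H(f,g_2)$ has (P) over $k'$. Now $(f,g_2)$ is an odd pair with $\deg g_2<\deg g_1$, so $H(f,g_2)$ has (P) by induction. By Lemma 2.2.2(i) and (ii), $S(f,g_1)$ has (P) over $k'$. By Lemma 2.2.2(iii), it has (P) over $k$.\eop

\sect{5.3. Proof of Theorem 1.1.1}

Regard $f$ and $g$ as binary forms of odd degree, by giving a polynomial of even degree a simple root at infinity. At most one of them acquires this root, so the forms are coprime and squarefree. The surface $S(f,g)$ is birational to the double cover of $\PP^1\times\PP^1$ defined by the form
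$$f(x_0,x_1)\,g(t_0,t_1)\,(x_1t_0-x_0t_1),$$
which has even degree in each pair of variables.

Over some extension of odd degree, $\PP^1$ has a rational point which is a root of neither form. Move it to infinity by the same automorphism of both factors. This identifies the surface birationally with that of an odd pair. By Theorem 4.1.3 and Lemma 2.2.2, $S(f,g)$ has (P) over $k$. Part (i) now follows from Proposition 2.2.3 and (1.3.2).

By (1.3.3), each of the hypotheses (a), (b), (c) implies that $\Sha(A/F)_{l^\infty}$ has corank at most $1$. By (i) the corank is $0$, so this group is finite. Part (ii) follows from the theorem of Kato and Trihan recalled after (1.3.3).\eop

\sect{5.4. Ranks in families of twists}

Ellenberg and Landesman [6, \S1.1] prove a form of the minimalist conjecture for Selmer coranks, and note that its versions for the Mordell-Weil rank and the analytic rank remain open. For the Jacobians of this paper, both versions follow.

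\stm{5.4.1. Corollary.} {\sl Let $q$ be odd and let $f\in\mathbb F_q[x]$ be squarefree of odd degree at least $3$. Consider the squarefree $g\in\mathbb F_{q^j}[t]$ of degree $n$ which are coprime to $f$, and their Jacobians $A$ over $F=\mathbb F_{q^j}(t)$. For $\rho=0,1$, let $P_\rho(j,n)$ be the proportion of these $g$ for which $\Sha(A/F)$ is finite and
$$\mathrm{rank}\,A(F)=\mathrm{ord}_{s=1}L(A/F,s)=\rho.$$
Then, with $n$ running over even integers,
$$\lim_{j\to\infty}\liminf_{n\to\infty}P_\rho(j,n)=\lim_{j\to\infty}\limsup_{n\to\infty}P_\rho(j,n)=\frac12.$$}

\pf By Theorem 1.1.1, $P_\rho(j,n)$ is the proportion of $g$ for which $\mathrm{Sel}_{l^\infty}(A/F)$ has corank $\rho$, for any $l\ne p$. The stated limits for this proportion are proved in [6, \S1.1] for the twists of a polarized abelian scheme $A_0/U$, under the following hypotheses. The scheme $A_0$ has multiplicative reduction of toric rank one at some point. The sheaf $A_0[l]$ is tame and geometrically irreducible. The prime $l$ exceeds $2\dim A_0+1$, and is prime to $q$, to the degree of the polarization and to the orders of the component groups. By (1.3.4), these hold for the Jacobian of $y^2=f(x)(x-t)$ when $l$ is large.\eop

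\chap{References}
\medskip
\parindent0pt\parskip3pt

[1] Brown M.L., Heegner Modules and Elliptic Curves. Lecture Notes in Mathematics 1849, Springer, 2004.

[2] Brown M.L., Structure of Tate-Shafarevich groups of elliptic curves over global function fields. arXiv, February 2016.

[3] Cisinski D.-C., D\'eglise F., \'Etale motives. Compos. Math. {\bf152} (2016), 556--666.

[4] Crawley-Boevey W., Kac's theorem for weighted projective lines. J. Eur. Math. Soc. {\bf12} (2010), 1331--1345; arXiv:math/0512078.

[5] Deligne P., Lusztig G., Representations of reductive groups over finite fields. Ann. of Math. {\bf103} (1976), 103--161.

[6] Ellenberg J.S., Landesman A., Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields. arXiv:2310.16286.

[7] Grothendieck A., Le groupe de Brauer III. In: Dix Expos\'es sur la Cohomologie des Sch\'emas, North-Holland, 1968, 88--188.

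[8] Guo J., On a generalization of a result of Waldspurger. Canad. J. Math. {\bf48} (1996), 105--142.

[9] Hall C., Big symplectic or orthogonal monodromy modulo $\ell$. Duke Math. J. {\bf141} (2008), 179--203.

[10] Heinloth J., Ng\^o B.C., Yun Z., Kloosterman sheaves for reductive groups. Ann. of Math. {\bf177} (2013), 241--310.

[11] Kato K., Trihan F., On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$. Invent. Math. {\bf153} (2003), 537--592.

[12] Katz N.M., Sarnak P., Random Matrices, Frobenius Eigenvalues, and Monodromy. AMS Colloquium Publications 45, 1999.

[13] Laszlo Y., Olsson M., The six operations for sheaves on Artin stacks II: adic coefficients. Publ. Math. IH\'ES {\bf107} (2008), 169--210.

[14] Liu S., Wang Z., Higher period integrals and derivatives of $L$-functions. arXiv:2504.00275.

[15] Logan A., Weinstein J., Higher modularity of elliptic curves over function fields. arXiv:2211.11149.

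[16] Mirkovi\'c I., Vilonen K., Geometric Langlands duality and representations of algebraic groups over commutative rings. Ann. of Math. {\bf166} (2007), 95--143.

[17] Patrikis S., Generalized Kuga-Satake theory and rigid local systems, I and II. arXiv:1407.1942, arXiv:1407.1941.

[18] Qiu C., The Gross-Zagier-Zhang formula over function fields. Math. Ann. {\bf384} (2022), 625--731.

[19] Tate J., On the conjectures of Birch and Swinnerton-Dyer and a geometric analog. S\'eminaire Bourbaki, expos\'e 306, 1966.

[20] Ulmer D., Elliptic curves and analogies between number fields and function fields. arXiv:math/0305320.

[21] Voevodsky V., Triangulated categories of motives over a field. In: Cycles, Transfers, and Motivic Homology Theories, Annals of Mathematics Studies 143, 2000, 188--238.

[22] Yun Z., Zhang W., Shtukas and the Taylor expansion of $L$-functions (II). Ann. of Math. {\bf189} (2019), 393--526.

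\end{document}
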